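\documentclass[draft]{IEEEtran}
\onecolumn
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{remark}{Remark}
\newtheorem{question}{Question}
\DeclareMathOperator{\cov}{cov}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\tr}{tr}
\newcommand{\E}{\mathbb{E}}

\title{Free Probability and Suboptimality of the Han-Kobayashi Region for Gaussian Z-Interference Channels with a Second Antenna}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Two long-standing questions on Gaussian Z-interference channels ask whether Gaussian inputs with power control achieve the capacity region, and whether the Han-Kobayashi region is tight.
We show that both answers can be negative once the interfered receiver has a second antenna, even an arbitrarily weak one.
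For every $d$ there is such a channel whose capacity region is strictly larger than the $d$-letter Han-Kobayashi region, with arbitrary inputs and arbitrary power control.
After adding a strong cross link, we obtain a single two-user Gaussian interference channel for which no finite-letter Han-Kobayashi region is tight.
The better inputs are large unitarily invariant random matrices.
The proof sets Cram\'er's theorem on the factors of a Gaussian distribution, which constrains the inputs in every fixed dimension, against its failure in free probability.
We also disprove a conjecture of Liu on isotropic Gaussian maximizers.
The capacity region of the single-antenna Z-interference channel is not determined here.
\end{abstract}

\section{Introduction}
The Han-Kobayashi (HK) region \cite{hk} is the standard inner bound for the two-user interference channel.
The simplest Gaussian model for which its tightness is in question is the Z-interference channel with weak interference,
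\begin{align}
Y_1=X_1+Z_1,\qquad Y_2=X_1+X_2+Z_1+Z_2,\label{scalar}
\end{align}
where $Z_i\sim\mathcal N(0,N_i)$ and the independent inputs obey average power constraints.
We list the facts that bear on this paper, and refer to \cite{egk} for background.
\begin{itemize}
\item Applying the HK bound to blocks of $d$ letters gives regions $\mathcal H_d$, and the closure of their union is the capacity region \cite{ahlswede}. For some discrete channels $\mathcal H_2$ is larger than $\mathcal H_1$ \cite{nxy}.
\item With Gaussian inputs, blocks give no advantage for \eqref{scalar} \cite{nairng}, but power control does. The resulting region is Costa's noiseberg region \cite{noiseberg,cgnn}.
\item Gaussian inputs are optimal at the corner points of \eqref{scalar} \cite{sato,costa,pw}. With multiple antennas they are optimal in certain strong and noisy regimes \cite{sckp}, and they are always within a constant gap of capacity \cite{kv}.
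\item If power control is forbidden, non-Gaussian inputs can do better. Abbe and Zheng \cite{az} found this for the symmetric channel, and Liu \cite{liu} for \eqref{scalar}, disproving a conjecture of Costa, Nair, Ng and Wang \cite{cnnw}.
\end{itemize}
Liu's mechanism is to skew the two inputs in opposite directions, so that their sum stays nearly Gaussian.
It is most visible in the limiting problem
\begin{align}
\sup\left\{h(X+Y)-h(X)-\tfrac12J(X)\colon \E[Y^2]\le L\right\},\label{limit}
\end{align}
where $J$ is the Fisher information. The Gaussian stationary point of \eqref{limit} is unstable for $1<L<3/2$.
However, Liu also showed that optimal power control never uses such a point.
The following questions were therefore left untouched.

\begin{question}\label{q}
For Gaussian Z-interference channels, do Gaussian inputs with power control achieve the capacity region? If not, is the HK region tight with general inputs, at least after passing to a bounded number of letters?
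\end{question}

We answer both in the negative when receiver 2 has two antennas. Our channel is
\begin{align}
Y_1&=X_1+cX_2+Z_1,\label{ch1}\\
Y_2&=(S,T),\qquad S=X_1+X_2+Z_1+Z_2,\qquad T=\sqrt{uH}\,X_2+Z_3.\label{ch2}
\end{align}
All signals are real scalars. The noises $Z_1,Z_2,Z_3$ are independent Gaussians with variances $1,u,1$, and the average powers of $X_1,X_2$ are at most $P,L$.
The case $c=0$ is a Z-interference channel with weak interference, and deleting $T$ from it gives \eqref{scalar}.
We take $1<L<3/2$, then $P$ large and $P\le H\le 2P$, and finally $u$ small. The results are as follows.
\begin{itemize}
\item For $c=0$, the capacity region is strictly larger than the HK region with Gaussian inputs, however many letters and whatever power control are used. For each $d$, it is also strictly larger than $\mathcal H_d$ once $u$ is small enough (Theorem~\ref{thmZ}).
\item For suitable $c>1$, one fixed channel has an achievable rate pair that lies outside $\mathcal H_d$ for \emph{every} $d$. The pair attains the sum capacity, and at that sum rate all the regions $\mathcal H_d$ fall short in $R_2$ by an amount independent of $d$ (Theorem~\ref{thmall}).
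\item The amended conjecture that Liu proposed for the scalar channel \cite[Conjecture~2]{liu} is false (Section~\ref{sec_conj}).
\end{itemize}

There are two ideas in the proof. The first is that a weak second antenna penalizes power control much more than it penalizes skewness.
It contributes about $uH/2$ times the mean square error of $X_2$ given $S$.
If $X_2$ is Gaussian with power $\ell$ and $S$ is Gaussian with variance $t\approx P$, this error is $\ell-\ell^2/t$.
The contribution thus has curvature of order $u$ in $\ell$, whereas skewness costs only $O(u/t)$.
This holds the Gaussian optimum inside the unstable range of \eqref{limit}.

The second idea separates a fixed number of letters from a growing number.
Near the sum capacity, a sum of the two independent inputs must be almost Gaussian.
In a fixed dimension, Cram\'er's theorem \cite{cramer} then makes $X_2$ almost Gaussian, and the gain from skewness disappears.
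But Bercovici and Voiculescu \cite{bv} discovered that the semicircle law is the free convolution of two laws that are not semicircular.
Random matrices with these spectra are non-Gaussian by a fixed amount per dimension, while the non-Gaussianness per dimension of their sum tends to zero. As channel inputs, they keep the gain.

The skewness mechanism, the threshold $3/2$ and their connection with Cram\'er's theorem are due to Liu.
We are not aware of an earlier use of the failure of the free Cram\'er theorem in a capacity problem.

{\bf Notation.} Entropies are in nats. We write $\gamma_\Gamma$ for the centered Gaussian law with covariance $\Gamma$, $D(\cdot\|\cdot)$ for relative entropy and $W_2$ for the quadratic Wasserstein distance. A random vector stands for its law in these expressions. All random vectors have finite second moments.

\section{The Han-Kobayashi Region in a Fixed Dimension}\label{sec_upper}
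The region $\mathcal H_d$ is the closure of the set of rate pairs that satisfy the seven HK inequalities (see \cite{cmge} or \cite[Chapter~6]{egk}) for some distribution $P_QP_{U_1X_1|Q}P_{U_2X_2|Q}$ with $X_1,X_2\in\mathbb R^d$, $\E\|X_1\|^2\le dP$ and $\E\|X_2\|^2\le dL$.
The powers are averaged over $Q$, so power control is allowed. We need only three of the inequalities:
\begin{align}
dR_2&\le I(X_2;Y_2|U_1,Q),\label{hk1}\\
d(R_1+R_2)&\le I(U_1,X_2;Y_2|Q)+I(X_1;Y_1|U_1,U_2,Q),\label{hk2}\\
d(R_1+R_2)&\le I(X_1,U_2;Y_1|Q)+I(X_2;Y_2|U_1,U_2,Q).\label{hk3}
\end{align}
Let $\mathcal G$ be the closure of the union, over all $d$, of the regions obtained when $X_2$ is conditionally Gaussian given $Q$. It contains the HK region with Gaussian inputs and power control.
Let $\mathcal C$ be the capacity region, and put
\[
V(\mathcal R):=\sup_{(R_1,R_2)\in\mathcal R}\{R_1+(1+u)R_2\}.
\]
Through Section~\ref{sec_all} we assume $1<L<3/2$, $P\ge4$, $P\le H\le2P$ and $0<u\le1/16$. Set
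\begin{gather}
t:=P+L+1,\qquad w:=\frac{L}{L-1}>3,\qquad a:=\frac1t+HL\Big(1-\frac Lt\Big)-\frac1w,\\
V_0(u):=\frac12\ln t+\frac u2(a+\ln L),\qquad C_{\rm sum}:=\frac12\ln(1+P+c^2L).
\end{gather}
In this section we show that, to first order in $u$, neither $\mathcal G$ nor any fixed $\mathcal H_d$ exceeds $V_0(u)$.
We begin with a form of the Wasserstein continuity of entropy \cite{pw}.

\begin{lemma}\label{lemW}
Let $A,B$ be random vectors in $\mathbb R^n$ with densities. Suppose that $B$ is the sum of a $\gamma_{sI}$ vector, $s>0$, and an independent vector. Then
\[
h(A)\le h(B)+\sqrt{n/s}\;W_2(A,B)+\frac{W_2^2(A,B)}{2s}.
\]
\end{lemma}
\begin{proof}
Let $e^{-F}$ be the density of $B$. The function $\|x\|^2/(2s)-F(x)$ is a log-Laplace transform, so $\nabla^2F\preceq I/s$. Convolution does not increase Fisher information, so $\E\|\nabla F(B)\|^2\le n/s$. Under an optimal coupling,
\[
h(A)\le\E F(A)\le\E F(B)+\E\langle\nabla F(B),A-B\rangle+\frac{\E\|A-B\|^2}{2s}.
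\]
Now apply the Cauchy-Schwarz inequality.
\end{proof}

For a centered $B\in\mathbb R^d$, measure its distance from Gaussianity by
\[
\omega(B):=\sqrt d\,W_2(B,\gamma_{\cov(B)})+\tfrac12W_2^2(B,\gamma_{\cov(B)}).
\]
The next lemma is a qualitative stability statement for Cram\'er's theorem; see \cite{bcg,gkm} for related results. Its constant depends on $d$.

\begin{lemma}\label{lemC}
For every $d$ and all $M,\eta>0$ there is $C<\infty$ with the following property. If $A,B\in\mathbb R^d$ are independent and centered, and $0\prec\Gamma\preceq MI$, then
\[
\omega(B)\le\eta+C\,D(A+B\|\gamma_\Gamma).
\]
\end{lemma}
\begin{proof}
Write $\Delta=D(A+B\|\gamma_\Gamma)$. Talagrand's inequality \cite{talagrand} gives $W_2^2(A+B,\gamma_\Gamma)\le2M\Delta$.

Consider a sequence $(A_k,B_k,\Gamma_k)$ with $\Delta_k\to0$. Along a subsequence $\Gamma_k$ converges, and $A_k+B_k$ converges in $W_2$ to a Gaussian law. In particular $\|A_k+B_k\|^2$ is uniformly integrable.
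Since $B_k=\E[A_k+B_k|B_k]$, the same is true of $\|B_k\|^2$, and likewise of $\|A_k\|^2$.
Along a further subsequence, $A_k$ and $B_k$ therefore converge in $W_2$ to laws whose convolution is Gaussian.
By Cram\'er's theorem, applied to each linear functional, the limit of $B_k$ is Gaussian, possibly degenerate. The covariances converge as well, so $\omega(B_k)\to0$ along this subsequence.

It follows that there is $\delta>0$ such that $\Delta\le\delta$ implies $\omega(B)\le\eta$. If $\Delta>\delta$, then
\[
\omega(B)\le\frac d2+2\E\|B\|^2\le\frac d2+2\E\|A+B\|^2\le\frac d2+4Md+8M\Delta,
\]
which is at most a constant multiple of $\Delta$.
\end{proof}

From now on write $X:=X_1+Z_1$ and $X^+:=X+Z_2$, so that $S=X^++X_2$. Define
\[
\phi(\ell):=\sup_{j\ge0}\{\ln(1+\ell j)-j\}
=\begin{cases}0,&0\le\ell\le1,\\ \ln\ell-1+1/\ell,&\ell\ge1.\end{cases}
\]
When $X_2$ is Gaussian, it is known that a Gaussian $X_1$ maximizes the functional in the next lemma \cite{blny,cnnw}. A simple bound suffices for us.

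\begin{lemma}\label{lemG}
Let $(U,X_1)$ and $X_2$ be independent, with $X_1,X_2\in\mathbb R^d$. Suppose that $X_2$ is centered and that its covariance $K$ has eigenvalues $\ell_1,\dots,\ell_d$. Then
\begin{align}
u\,h(S|U)+h(X|U)-(1+u)h(X^+|U)\le\frac u2\sum_i\phi(\ell_i)+u\,\omega(X_2).\label{psi}
\end{align}
\end{lemma}
\begin{proof}
It suffices to prove this for each value of $U$. By Lemma~\ref{lemW}, replacing $X_2$ by a $\gamma_K$ vector lowers $h(S)$ by at most $\omega(X_2)$. So assume $X_2\sim\gamma_K$, with $K$ diagonal.
Let $\mathbf J$ be the Fisher information matrix of $X^+$. By de Bruijn's identity and the monotonicity of Fisher information,
\[
h(X^+)-h(X)\ge\frac u2\tr\mathbf J.
\]
By the matrix Fisher information inequality \cite{zamir}, the Fisher matrix of $X^++\sqrt sX_2$ is at most $(\mathbf J^{-1}+sK)^{-1}$. De Bruijn's identity and Hadamard's inequality then give
\[
h(S)-h(X^+)\le\frac12\int_0^1\tr\big(K(\mathbf J^{-1}+sK)^{-1}\big)ds
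=\frac12\ln\det(I+K^{1/2}\mathbf JK^{1/2})\le\frac12\sum_i\ln(1+\ell_i\mathbf J_{ii}).
\]
Multiply this by $u$ and subtract the previous bound.
\end{proof}

\begin{proposition}\label{propU}
Let $C_0:=32+HL/2$. The following hold for the channel \eqref{ch1}--\eqref{ch2} with $c\ge0$.
\begin{enumerate}
\item $V(\mathcal G)\le V_0(u)+C_0u^2$.
\item For each fixed $d$, $V(\mathcal H_d)\le V_0(u)+o(u)$ as $u\to0$.
\item Suppose $c^2\ge1+uH$. For every $d$, each point of $\mathcal H_d$ satisfies $R_1+R_2\le C_{\rm sum}$. If equality holds, then $R_1+(1+u)R_2\le V_0(u)+C_0u^2$.
\end{enumerate}
\end{proposition}
\begin{proof}
Subtracting the conditional means given $Q$ changes no mutual information and increases no power, so we assume that they vanish. Write $U=U_1$.
Fix a value of $Q$, and omit it from the notation until we average over it.

By independence, $I(X_1;Y_1|U,U_2)\le I(X_1;Y_1|U,X_2)$. Moreover,
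\begin{align}
I(U,X_2;Y_2)+I(X_1;Y_1|U,X_2)=h(S)-h(Z_1)+I(X_2;T|S)+h(X|U)-h(X^+|U).\label{sum}
\end{align}
Indeed, $I(U,X_2;S)=h(S)-h(X^+|U)$, $I(U,X_2;T|S)=I(X_2;T|S)$, and $I(X_1;Y_1|U,X_2)=h(X|U)-h(Z_1)$.
With $K=\cov(X_2)$ we also have
\begin{align}
I(X_2;Y_2|U)\le h(S|U)-h(X^+|U)+\frac{uH}2\tr K.\label{r2}
\end{align}

Next we bound the first three terms on the right of \eqref{sum}. Work in an eigenbasis of $K$, with eigenvalues $\ell_i$. Put $\bar\ell=\min\{\ell,2\}$ and
\[
\Lambda:={\rm diag}(\bar\ell_i/t),\qquad\Gamma:=(I/t-uH\Lambda^2)^{-1},\qquad\Delta:=D(S\|\gamma_\Gamma).
\]
Since $uH\bar\ell_i^2/t\le8u\le1/2$, we have $tI\preceq\Gamma\preceq2tI$. Estimating $X_2$ by $\Lambda S$ gives
\[
I(X_2;T|S)\le\frac{uH}2\E\|X_2-\Lambda S\|^2=\frac{uH}2\left(\tr K-2\tr(\Lambda K)+\E[S^\top\Lambda^2S]\right).
\]
Add to this the identity $h(S)=\frac12\ln\det(2\pi\Gamma)+\frac12\E[S^\top\Gamma^{-1}S]-\Delta$. The terms in $S^\top\Lambda^2S$ cancel. Using $-\ln(1-x)\le x+x^2$ on $[0,1/2]$, we get
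\begin{align}
h(S)-h(Z_1)+I(X_2;T|S)\le\frac d2\ln t+\frac{\E\|S\|^2-dt}{2t}+\frac{uH}2\sum_if(\ell_i)+32du^2-\Delta,\label{mac}
\end{align}
where $f(\ell):=\ell-(2\ell\bar\ell-\bar\ell^2)/t$.

The function $Hf+\phi$ is continuously differentiable and nondecreasing. It is also concave: on $(0,2)$ we have $Hf''=-2H/t\le-1$ and $\phi''\le1$ away from $\ell=1$, while on $(2,\infty)$ we have $f''=0$ and $\phi''=(2-\ell)/\ell^3<0$.
By Jensen's inequality and the power constraint, the average of $(Hf+\phi)(\ell_i)$ over $i$ and $Q$ is at most
\[
Hf(L)+\phi(L)=HL(1-L/t)+\ln L-1/w.
\]
The average of $\E\|S\|^2$ over $Q$ is at most $d(t+u)$. Now add $u$ times \eqref{hk1} to \eqref{hk2}, and apply \eqref{psi}--\eqref{mac}. This yields
\begin{align}
R_1+(1+u)R_2\le V_0(u)+C_0u^2+\frac1d\,\E_Q[u\,\omega(X_2)-\Delta].\label{master}
\end{align}

Part 1 follows, since $\omega$ vanishes on Gaussian vectors.
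For part 2, fix $\eta>0$. Lemma~\ref{lemC}, applied to $S=X^++X_2$, gives $\omega(X_2)\le\eta+C\Delta$ with $C$ independent of $u$. Once $uC\le1$, the last term of \eqref{master} is at most $u\eta$.

For part 3, note that given $X_1$, the output $Y_2$ is equivalent to a Gaussian observation of $X_2$ with squared gain $(1+u)^{-1}+uH\le c^2$ and unit noise. Hence
\[
I(X_2;Y_2|U_1,U_2,Q)\le I(X_2;Y_2|X_1,U_2,Q)\le I(X_2;Y_1|X_1,U_2,Q).
\]
For each value of $Q$, let $\Delta':=D(Y_1\|\gamma_{(1+P+c^2L)I})$. Then \eqref{hk3} gives
\[
d(R_1+R_2)\le I(X_1,X_2;Y_1|Q)\le dC_{\rm sum}-\E_Q\Delta'.
\]
Lemma~\ref{lemC}, applied to $Y_1=X+cX_2$, gives $\omega(X_2)\le\omega(cX_2)\le\eta+C\Delta'$. So \eqref{master} implies
\[
R_1+(1+u)R_2\le V_0(u)+C_0u^2+u\eta+uC\,(C_{\rm sum}-R_1-R_2).
\]
This inequality and $R_1+R_2\le C_{\rm sum}$ pass to the closure $\mathcal H_d$. When $R_1+R_2=C_{\rm sum}$ the term containing $C$ vanishes, and we let $\eta\to0$.
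\end{proof}

\section{Non-Gaussian Inputs via Free Probability}\label{sec_free}
\subsection{Preparations}
Let $n=m^2$, and identify $\mathbb R^n$ with the Hermitian $m\times m$ matrices under the inner product $\langle A,B\rangle=m\tr(AB)$.
If $\hat\mu_A$ is the empirical eigenvalue distribution of $A$, then $\|A\|^2/n=\int x^2d\hat\mu_A$.
A $\gamma_{sI}$ vector becomes a matrix from the Gaussian unitary ensemble. As $m\to\infty$, its eigenvalue distribution tends to the semicircle law $\sigma_s$ of variance $s$, and its operator norm tends to $2\sqrt s$, both in probability.

For a compactly supported law $\mu$, let $g(z)=\int(z-x)^{-1}d\mu(x)$. Its $R$-transform is defined by $1/g(z)+R(g(z))=z$ for large $z$, and $R$-transforms add under the free convolution $\boxplus$. The free entropy is
\[
\chi(\mu):=\iint\ln|x-y|\,d\mu(x)d\mu(y)+\tfrac34+\tfrac12\ln2\pi.
\]
We use the following published facts.
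\begin{itemize}
\item[(F1)] There is $\epsilon_0>0$ such that, whenever $|b|\le\epsilon_0v^{3/2}$, the function $vz+bz^2$ is the $R$-transform of a compactly supported law $\mu_{v,b}$ \cite{bv}. Its first four moments are $0,v,b,2v^2$. We have $\mu_{v,0}=\sigma_v$, and dilation by $\alpha$ turns $\mu_{v,b}$ into $\mu_{\alpha^2v,\alpha^3b}$.
\item[(F2)] Take finitely many sequences of deterministic Hermitian matrices with bounded operator norms and convergent eigenvalue distributions. Conjugate them by independent Haar unitaries, and add them to an independent $\gamma_{sI}$ matrix. The eigenvalue distribution of the sum converges weakly, in probability, to the free convolution of the limits and $\sigma_s$ \cite{v91,hp}.
\item[(F3)] Let $\mu$ be supported in $(-r,r)$. Let $\mathcal M_m(k,\delta)$ be the set of Hermitian $A$ with operator norm at most $r$ such that the first $k$ moments of $\hat\mu_A$ are within $\delta$ of those of $\mu$. Then $\lim_mn^{-1}\ln\vol\mathcal M_m(k,\delta)$ exists, and it decreases to $\chi(\mu)$ as $k\to\infty$ and $\delta\to0$ \cite{v94}, \cite[Section~5.6]{hp}.
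\item[(F4)] If $\mu=\nu\boxplus\sigma_s$ with $s>0$, then $\mu$ has a continuous density, $g$ extends continuously to the closed upper half-plane, and $|g|\le s^{-1/2}$ \cite{biane}. For such a compactly supported $\mu$, put $\xi=2\,{\rm Re}\,g$ on $\mathbb R$ and $\Phi(\mu):=\int\xi^2d\mu$. Then $\int x\xi\,d\mu=1$, and \cite{v98}
\begin{align}
\chi(\mu)=\frac12\ln2\pi e+\frac12\int_0^\infty\Big(\frac1{1+y}-\Phi(\mu\boxplus\sigma_y)\Big)dy.\label{debruijn}
\end{align}
\end{itemize}

\subsection{Entropy Calculation}
Define the free Fisher excess and the free entropy deficit by
\[
e(v,b):=\Phi(\mu_{v,b})-\frac1v,\qquad\mathcal D(v,b):=\frac12\ln(2\pi ev)-\chi(\mu_{v,b}).
\]
Both are even in $b$. Expansions similar to the next one occur in the free central limit theorem \cite{cg}.

\begin{lemma}\label{lemE}
For every $\eta\in(0,1)$ there is $b_0\in(0,\epsilon_0)$ such that, for $v\ge1$ and $|b|\le b_0$,
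\begin{align}
(1-\eta)\frac{b^2}{v^4}\le e(v,b)\le(1+\eta)\frac{b^2}{v^4},\qquad\mathcal D(v,b)=\frac12\int_v^\infty e(s,b)\,ds.\label{expand}
\end{align}
\end{lemma}
\begin{proof}
Let $\mu=\mu_{1,\beta}$ with $\beta$ small. Then $\mu=\mu_{1/2,\beta}\boxplus\sigma_{1/2}$, so (F4) applies and $|g|\le\sqrt2$.
The identity $1+g^2+\beta g^3=zg$ holds near infinity, hence on the closed upper half-plane.
At a real $x$ where the density is positive, $g(x)$ is not real. The imaginary and real parts of $x=1/g+g+\beta g^2$ then give
\[
|g|^{-2}=1+\beta\xi,\qquad x=\xi+\beta(\xi^2-|g|^2).
\]
Thus $x$ is bounded, $\xi=x+O(\beta)$ and $|g|^2=1+O(\beta)$, uniformly on a set of full $\mu$-measure. Since $\int x^2d\mu=\int x\xi\,d\mu=1$,
\[
\Phi(\mu)-1=\int(x-\xi)^2d\mu=\beta^2\Big(\int(x^2-1)^2d\mu+O(\beta)\Big)=\beta^2(1+O(\beta)).
\]
By scaling, $e(v,b)=v^{-1}e(1,bv^{-3/2})$, which proves the bounds on $e$.
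The formula for $\mathcal D$ follows from \eqref{debruijn}, because $\mu_{v,b}\boxplus\sigma_y=\mu_{v+y,b}$ and $\int_0^\infty(\frac1{1+y}-\frac1{v+y})dy=\ln v$.
\end{proof}

We now define the inputs. Divide $[0,1]$ into $m$ equal intervals, and let $\lambda_1,\dots,\lambda_m$ be the averages of the quantile function of $\mu_{v,b}$ over them.
Let $M_{v,b}\in\mathbb R^n$ be ${\rm diag}(\lambda_1,\dots,\lambda_m)$ conjugated by a Haar unitary.
This vector is centered, it satisfies $\|M_{v,b}\|^2\le nv$ by Jensen's inequality, and its eigenvalue distribution tends to $\mu_{v,b}$.

We say that a sequence of vectors $Y\in\mathbb R^n$ has \emph{type} $(v,b)$ if $Y=Z+\sum_i\alpha_iM_{v_i,b_i}$ is a finite sum of independent terms, where $Z\sim\gamma_{sI}$ with $s>0$, and
\[
v=s+\sum_i\alpha_i^2v_i,\qquad b=\sum_i\alpha_i^3b_i.
\]
The entropy of a unitarily invariant matrix in Gaussian noise is a familiar object in matrix denoising; see, e.g., \cite{bm}. We give a short proof of the formula that we need.

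\begin{lemma}\label{lemM}
If $Y$ has type $(v,b)$ with $v\ge1$ and $|b|\le b_0$, then
\[
\lim_{m\to\infty}\frac{h(Y)}n=\frac12\ln(2\pi ev)-\mathcal D(v,b).
\]
\end{lemma}
\begin{proof}
Let $\mu=\mu_{v,b}$. The right side is $\chi(\mu)$, which is finite by Lemma~\ref{lemE}.
Choose $r$ so large that $\mu$ is supported in $(-r,r)$ and the operator norm of $Y$ is at most $r$ with probability tending to one.
By (F2), $p:=\mathbb P(Y\in\mathcal M_m(k,\delta))\to1$. Conditioning on this event and on its complement gives
\[
h(Y)\le\ln2+p\ln\vol\mathcal M_m(k,\delta)+(1-p)\frac n2\ln\frac{2\pi ev}{1-p}.
\]
By (F3), $\limsup h(Y)/n\le\chi(\mu)$.

For the other direction, let $A$ be uniform on $\mathcal M_m(k,\delta)$. Both $A$ and $Y$ are unitarily invariant. Couple them by listing their eigenvalues in increasing order and using the same Haar eigenvectors. This shows that
\[
\frac1nW_2^2(A,Y)\le\E W_2^2(\hat\mu_A,\hat\mu_Y)\le2\E W_2^2(\hat\mu_A,\mu)+2\E W_2^2(\hat\mu_Y,\mu).
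\]
The last term tends to zero, by (F2), the operator norm bound, and the boundedness of $\|Y\|^2/n$ in $L^2$.
The preceding term is small uniformly in $m$ when $k$ is large and $\delta$ is small, because convergence of moments on $[-r,r]$ implies convergence in $W_2$.
Since $h(A)=\ln\vol\mathcal M_m(k,\delta)$, Lemma~\ref{lemW} and (F3) give $\liminf h(Y)/n\ge\chi(\mu)$.
\end{proof}

\begin{remark}
Independent vectors of types $(2,b)$ and $(2,-b)$, with $b\neq0$, each have an entropy deficit of order $n$. Their sum has type $(4,0)$ and a deficit of $o(n)$. Thus the regularized entropic stability of Cram\'er's theorem \cite{bcg} has no dimension-free analogue per coordinate.
\end{remark}

\section{Suboptimality for Z-Interference Channels}\label{sec_Z}
We first construct a rate pair for a channel with $c>1$. Removing the cross link can only help, so the same pair serves for $c=0$.

\begin{proposition}\label{propA}
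For every $L\in(1,3/2)$ there is $\zeta>0$ such that the following holds for all sufficiently large $P$ and all $H\in[P,2P]$.
There is a nondegenerate interval of numbers $\kappa\ge H$ such that, for $c^2=1+\kappa u$ and all sufficiently small $u$, the region $\mathcal C$ contains a pair with
\begin{align}
R_1^*+R_2^*=C_{\rm sum},\qquad R_1^*+(1+u)R_2^*\ge V_0(u)+\frac{\zeta u}2-O(u^2).\label{gain}
\end{align}
\end{proposition}
\begin{proof}
\emph{Choice of parameters.} Since $w>3$, we can choose $\eta\in(0,1)$ with $(1-\eta)/3>(1+\eta)/w$. Take $b=b_0$ from Lemma~\ref{lemE} and put $\varrho:=(1+\eta)b^2/w^4$. By \eqref{expand}, there is $\zeta>0$ such that
\begin{align}
2\mathcal D(w,b)\ge(1-\eta)\frac{b^2}{3w^3}>\varrho+5\zeta.\label{margin}
\end{align}
These choices depend only on $L$. Let $\tau:=P-w$, and let $\kappa$ be any number with
\begin{align}
a-\varrho-3\zeta\le\frac{\kappa L}t\le a-\varrho-2\zeta.\label{kappa}
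\end{align}
Then $\kappa=H(t-L)+O(t)$ as $P\to\infty$, so $\kappa\ge H$ for large $P$. We also take $P$ so large that $\tau>L/\ln L$ and
\begin{align}
H\Big(\frac{L^2}{\tau+L}-\frac{L^2}t+\frac{2b^2}{\tau^2}\Big)\le\zeta.\label{large}
\end{align}
This is possible because $\tau+L=t-w-1$, so the left side is $O(1/P)$. From now on only $u$ tends to zero.

\emph{The inputs.} Let $b':=(1-c^3)b=O(u)$ and $Z_0\sim\gamma_{\tau I}$. With all summands independent, set
\[
U=Z_0+M_{1,b'},\qquad X_p=M_{w-1,-b},\qquad X_1=U+X_p,\qquad X_2=M_{L,b}.
\]
The power constraints hold. The relevant vectors have the following types.
\[
\begin{array}{c|c@{\qquad\qquad}c|c}
\text{vector}&\text{type}&\text{vector}&\text{type}\\\hline
X-U&(w,-b)&Y_1-U&(w+c^2L,-b')\\
X^+-U&(w+u,-b)&Y_1&(1+P+c^2L,0)\\
S-U&(w+u+L,0)&S&(t+u,b')
\end{array}
\]
Write $\mathsf h$ and $\mathsf I$ for the limits of $h/n$ and $I/n$ as $m\to\infty$ with $u$ fixed. For the bounded quantities involving $T$, we take these limits along a common subsequence.
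Lemmas~\ref{lemE} and~\ref{lemM}, together with $\mathcal D(v,b')=O(u^2)$, give
\begin{align}
\mathsf I(X_1,X_2;Y_1)&=C_{\rm sum},\label{a1}\\
\mathsf h(S)-\mathsf h(Z_1)&=\frac12\ln t+\frac u{2t}+O(u^2),\label{a2}\\
\mathsf h(X^+|U)-\mathsf h(X|U)&=\frac12\int_w^{w+u}\Big(\frac1s+e(s,b)\Big)ds\le\frac u2\Big(\frac1w+\varrho\Big).\label{a3}
\end{align}
Since $1+L/w=L$, they also show that both $\mathsf I(X_2;S|U)$ and $\mathsf I(X_2;Y_1|U)$ equal
\begin{align}
\tfrac12\ln L+\mathcal D(w,b)+O(u).\label{a4}
\end{align}

\emph{The second antenna.} The vector $S$ is a degraded version of $X_2+Z_0$, so
\[
I(X_2;T|S)=h(T|S)-h(Z_3)\ge I(X_2;T|X_2+Z_0).
\]
By Lemma~\ref{lemM}, observing $X_2$ in white noise of variance $1/y$ gives the limiting information
\[
i(y):=\tfrac12\ln(1+yL)-\mathcal D(L+1/y,b).
\]
The pair $(X_2+Z_0,T)$ is equivalent to one such observation with $y=1/\tau+uH$. By \eqref{expand} we have $y^{-2}e(L+1/y,b)\le2b^2y^2$. Therefore
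\begin{align}
\mathsf I(X_2;T|S)&\ge i(1/\tau+uH)-i(1/\tau)
=\frac12\int_{1/\tau}^{1/\tau+uH}\Big(\frac L{1+yL}-\frac{e(L+1/y,b)}{y^2}\Big)dy\nonumber\\
&\ge\frac{uH}2\Big(L-\frac{L^2}{\tau+L}-\frac{2b^2}{\tau^2}\Big)-O(u^2)\nonumber\\
&\ge\frac u2\Big(HL\Big(1-\frac Lt\Big)-\zeta\Big)-O(u^2),\label{a5}
\end{align}
where the last step is \eqref{large}. Substituting \eqref{a2}, \eqref{a3} and \eqref{a5} in the identity \eqref{sum}, we find
\begin{align}
\mathsf I(U,X_2;Y_2)+\mathsf I(X_1;Y_1|U,X_2)\ge\frac12\ln t+\frac u2(a-\varrho-\zeta)-O(u^2)>C_{\rm sum}\label{a6}
\end{align}
for small $u$. The last inequality uses \eqref{kappa} and
\begin{align}
C_{\rm sum}=\frac12\ln t+\frac u2\cdot\frac{\kappa L}t+O(u^2).\label{csum}
\end{align}

\emph{The code.} Treat $n$ channel uses as one symbol. Draw three independent random codebooks from the laws of $U$, $X_p$ and $X_2$, with rates $R_c$, $R_p$ and $R_2^*$. Transmitter 1 sends the sum of the first two codewords.
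Each receiver decodes $(U,X_2)$ while treating $X_p$ as noise, and receiver 1 then decodes $X_p$.
By the random coding theorem for the multiple access channel \cite{egk}, and because $\mathcal C$ is closed, positive rates are achievable if $R_p\le\mathsf I(X_1;Y_1|U,X_2)$ and, for $k=1,2$,
\begin{align}
R_2^*\le\mathsf I(X_2;Y_k|U),\qquad R_c+R_2^*\le\mathsf I(U,X_2;Y_k),\qquad R_c\le\mathsf I(U;Y_k|X_2).\label{conditions}
\end{align}
Choose
\[
R_2^*=\tfrac12(\ln L+\varrho+4\zeta),\qquad R_p=\mathsf I(X_1;Y_1|U,X_2),\qquad R_c=C_{\rm sum}-R_p-R_2^*.
\]
Here $R_c>0$ for large $P$, since $R_p\le\frac12\ln w$.
The first condition in \eqref{conditions} follows from \eqref{margin} and \eqref{a4}.
The second follows from \eqref{a1} for $k=1$ and from \eqref{a6} for $k=2$.
The third follows from the second and the chain rule, because for small $u$ the noise $Z_0$ ensures that
\[
\mathsf I(X_2;Y_k)\le\frac L2\Big(\frac{c^2}\tau+uH\Big)<\frac12\ln L<R_2^*.
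\]
So $(R_1^*,R_2^*)\in\mathcal C$ with $R_1^*=R_c+R_p$. Finally, \eqref{kappa} and \eqref{csum} give
\[
C_{\rm sum}+uR_2^*\ge\frac12\ln t+\frac u2(a+\ln L+\zeta)-O(u^2),
\]
which is \eqref{gain}.
\end{proof}

\begin{theorem}\label{thmZ}
For every $L\in(1,3/2)$ there is $\zeta>0$ such that, for all sufficiently large $P$ and all $H\in[P,2P]$, the Z-interference channel \eqref{ch1}--\eqref{ch2} with $c=0$ has the following properties.
\begin{enumerate}
\item For all sufficiently small $u$, $V(\mathcal C)\ge V(\mathcal G)+\zeta u/4$.
\item For every $d\ge1$ there is $u_d>0$ such that $V(\mathcal C)\ge V(\mathcal H_d)+\zeta u/4$ whenever $0<u<u_d$.
\end{enumerate}
In particular, Gaussian inputs with power control do not achieve the capacity region, and the HK region with arbitrary inputs is not tight.
\end{theorem}
\begin{proof}
A code for the channel with $c>0$ also works for $c=0$: receiver 1 can add $c$ times a uniformly chosen codeword of user 2 to its output.
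So Proposition~\ref{propA} gives $V(\mathcal C)\ge V_0(u)+\zeta u/2-O(u^2)$. Compare this with parts 1 and 2 of Proposition~\ref{propU}.
\end{proof}

\section{A Channel for Which No Finite Number of Letters Suffices}\label{sec_all}
In Theorem~\ref{thmZ} the channel depends on $d$, because $S$ is only required to be approximately Gaussian.
With the cross link present, the sum capacity requires $Y_1$ to be exactly Gaussian, and the dependence on $d$ disappears.

\begin{theorem}\label{thmall}
Let $L,\zeta,P,H,\kappa$ be as in Proposition~\ref{propA}, and let $c^2=1+\kappa u$. For every sufficiently small $u$, the channel \eqref{ch1}--\eqref{ch2} has sum capacity $C_{\rm sum}$. It has an achievable pair $(R_1^*,R_2^*)$ with this sum such that, for every $d\ge1$,
\[
(R_1,R_2)\in\mathcal H_d,\quad R_1+R_2=C_{\rm sum}\qquad\Longrightarrow\qquad R_2\le R_2^*-\zeta/4.
\]
Consequently $\bigcup_{d\ge1}\mathcal H_d\neq\mathcal C$.
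\end{theorem}
\begin{proof}
Since $\kappa\ge H$, part 3 of Proposition~\ref{propU} applies. Its sum rate bound extends to $\mathcal C$, which is the closure of $\bigcup_d\mathcal H_d$. The pair in Proposition~\ref{propA} attains that bound.
If a point of $\mathcal H_d$ also attains it, then
\[
C_{\rm sum}+uR_2\le V_0(u)+C_0u^2,\qquad C_{\rm sum}+uR_2^*\ge V_0(u)+\frac{\zeta u}2-O(u^2).
\]
Neither inequality involves $d$. Subtracting them gives $R_2^*-R_2\ge\zeta/2-O(u)\ge\zeta/4$.
\end{proof}

\begin{remark}
The numbers $\eta$, $b$ and $\zeta$ can be kept fixed when $L$ varies slightly, and the error terms are locally uniform in $(L,P,H,\kappa)$. Theorem~\ref{thmall} therefore covers a set with nonempty interior in the five-parameter family \eqref{ch1}--\eqref{ch2}.
\end{remark}

\section{A Counterexample to the Amended Conjecture}\label{sec_conj}
We return to the scalar channel \eqref{scalar}. Consider maximizing
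\begin{align}
u\,h(X_1+X_2+Z_1+Z_2)+h(X_1+Z_1)-(1+u)h(X_1+Z_1+Z_2)\label{liu}
\end{align}
over independent $X_i\in\mathbb R^d$ with $\E\|X_i\|^2\le dq_i$.
Liu \cite[Conjecture~2]{liu} conjectured that isotropic Gaussians are maximizers for all $d$ exactly when power control does not increase the one-letter Gaussian HK value of $R_1+(1+u)R_2$.

\begin{proposition}
The conjecture fails for $N_1=N_2=u=1$ and $(q_1,q_2)=(1,5)$.
\end{proposition}
\begin{proof}
For scalar Gaussian inputs with variances $k$ and $\ell$, twice the value of \eqref{liu} is
\[
\psi(k,\ell)=\ln(k+2+\ell)+\ln(k+1)-2\ln(k+2).
\]
This increases in $\ell$, and $\partial_k\psi(k,5)$ has the sign of $1-2k$. The best isotropic value per coordinate is therefore $\psi(1/2,5)=\ln(9/5)$.
Instead, use the variances $(20,0)$ on a fraction $p$ of the coordinates and $(1/2,5/(1-p))$ on the others. For small $p$ the constraints hold. The derivative of the value at $p=0$ is
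\[
\ln\frac{21}{22}-\ln\frac95+\frac23>0.
\]
So isotropic Gaussians are not maximizers when $d$ is large.

It remains to show that power control does not help. At powers $(q,\ell)$, twice the one-letter Gaussian HK value is $\ln(q+2+\ell)+\max_{0\le k\le q}\psi(k,\ell)$ \cite{liu}.
It suffices to show that this function, minus $(q+2+\ell)/8+2\ell/15$, is largest at $(1,5)$.
Put $x=k+2$, $y=x+\ell$ and $z=q+2+\ell$, so that $2\le x\le y\le z$. The expression to maximize becomes
\[
\Big[\ln z-\frac z8\Big]+\Big[\ln y-\frac{2y}{15}\Big]+\theta(x),\qquad\theta(x):=\ln\frac{x-1}{x^2}+\frac{2x}{15}.
\]
The derivative $\theta'(x)$ has the sign of $(2x-5)(x-6)$.
For $x\le6$, the three terms are separately maximized at $(x,y,z)=(5/2,15/2,8)$. This corresponds to $(q,\ell)=(1,5)$ and has the value $\ln8-5/3+\ln(9/5)$.
For $x\ge6$ we have $\theta(x)\le\theta(y)$, so the expression is at most
\[
\ln z-\frac z8+\ln\Big(1-\frac1y\Big)\le\ln(z-1)-\frac z8\le\ln8-\frac98.
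\]
This is smaller, since $\ln(9/5)>13/24$.
\end{proof}

The inputs in this example are Gaussian and give no rate pair outside the noiseberg region. We draw no conclusion from it about the capacity region of \eqref{scalar}.

\section{Discussion}
Question~\ref{q} is not settled here for the single-antenna channel \eqref{scalar}.
Without $T$, the function $Hf+\phi$ in Proposition~\ref{propU} loses its concavity, and power control moves the Gaussian optimum into the stable range, as shown in \cite{liu}.
Theorem~\ref{thmZ} does constrain a positive answer. The gain $\sqrt{uH}$ of the second antenna tends to zero with $u$, so a proof covering all scalar channels must use a property that an arbitrarily weak extra observation can destroy.

The improvements obtained here are small, and we have not optimized them. The thresholds $u_d$ come from a compactness argument.
We do not know whether one fixed Z-interference channel can defeat every $\mathcal H_d$, as the channel of Theorem~\ref{thmall} does.
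For that channel the end point of the sum capacity face is also unknown. Theorem~\ref{thmall} shows that the HK bound does not attain it with inputs of any fixed dimension, and it is natural to ask whether a variational problem for free entropy describes it.

\end{document}
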